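# Quantum exchange processes: reducibility, transport, non-abelian hydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study open quantum dynamics on $\mathbb Z^d$ whose conserved quantities do not commute. The generator consists of an arbitrary finite-range Hamiltonian and a noise of any positive strength, both invariant under the unitary group of an on-site matrix algebra. We prove that, in the diffusive scaling, the local state follows a matrix-valued diffusion equation with real-analytic coefficients, as long as its solution is smooth. For $SU(2)$-invariant spin-$\frac12$ systems we show that the solution stays smooth forever. In particular, we derive an equation of Landau–Lifshitz type from the noisy quantum Heisenberg model, for all times and in every dimension.

**AMSSC:** 82C10, 81S22, 60K35, 35K59.

## 1 Introduction

Open quantum random walks were introduced in [APSS] as quantum counterparts of Markov chains. Their ergodic theory was built by Carbone and Pautrat in [CP], who name quantum exclusion processes among the possible applications. Much of that theory runs parallel to the classical one, but the reducible case does not. The decomposition into minimal enclosures may fail to be unique, and invariant states then carry coherences between the components ([BN], [CP, section 7]). In other words, the conserved quantities may form a non-commutative algebra.

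For a classical system of many particles, finding the invariant measures is only a first step, and one next asks how a large system approaches them. The answer is a hydrodynamic limit: equilibrium is reached locally, and the local values of the conserved quantities solve a nonlinear diffusion equation (see [KL]). In this article we answer the same question when the conserved quantities do not commute. The hydrodynamic variable is then a density matrix, and coherences are transported along with populations.

The simplest instance is the spin-$\frac12$ Heisenberg model with coupling $J$, in which neighbouring spins are also swapped at random with rate $\gamma>0$. For all $J$, $\gamma$ and $d$, we prove that a smooth magnetization profile with $|m|<1$ evolves, at all times of the diffusive scale, according to
$$\partial_t m=\sum_{i=1}^d\partial_i\Big(D_\parallel\,(\partial_i m)_\parallel+D_\perp\,(\partial_i m)_\perp-\Omega\,\frac m{|m|}\times\partial_i m\Big).\tag{1.1}$$
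The components are taken along and across $m$, the three coefficients are analytic functions of $|m|$, and the last term is the Landau–Lifshitz precession. This is a special case of Theorems 5.1 and 6.1, which allow any invariant finite-range Hamiltonian.

Equations of this form go back to Leggett [Le]. For lattice models with a non-abelian symmetry they were obtained by effective field theory in [GDCNL]. Whether the noisy Heisenberg chain is diffusive at all has been debated: a logarithmic divergence was proposed in [DGVW], and a finite diffusion constant in [CLH]. On the rigorous side, the Landau–Lifshitz equation is known in large-spin and mean-field limits [FKL], and the Euler equations were derived from quantum dynamics under unproved ergodicity assumptions [NY]. For open chains with a single conserved quantity there are exact solutions without interaction ([Ei], [Zn]) and lower bounds on diffusion [AD]. We know of no earlier hydrodynamic limit for a short-range interacting quantum system with non-commuting conserved quantities.

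We rely on the following earlier ideas:

- the perturbation of a Hamiltonian dynamics by a conservative noise [OVY], and Yau's relative entropy method [Ya], which we run with measure-valued solutions in the spirit of [BDS];
- the non-gradient method of Varadhan [Va] and Quastel [Qu], combined with relative entropy in [FUY] and with a sector condition in [Ko];
- the use of a product basis to prove regularity of diffusion coefficients ([LOV], [Be]);
- the use of a scalar subsolution to prove regularity for strongly coupled parabolic systems (see [Wi]).

Two observations adapt these to the quantum setting. First, an invariant Hamiltonian defines a bounded perturbation of the Dirichlet form, on a Hilbert space that does not depend on the local state. Second, the entropy production can be bounded from below with the sharp constant, by measuring the local state on an auxiliary box.

The article is organized as follows. Section 2 defines the processes and describes their invariant states. Section 3 constructs the diffusion matrix. Section 4 studies the local structure of the evolved state, and section 5 deduces the hydrodynamic limit. Section 6 shows that, for spin $\frac12$, this limit holds at all times. Section 7 is devoted to examples, and proves (1.1). The noise is essential to our proofs, and we treat only smooth, faithful initial profiles.

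## 2 Quantum exchange processes

In this section we define the dynamics and fix notation. Let $d\ge1$, $q\ge2$, and let $\mathfrak n$ be a unital $*$-subalgebra of $M_q(\mathbb C)$, with commutant $\mathfrak n'$. The main case is $\mathfrak n=M_q(\mathbb C)$. We denote by $\mathcal S$ the set of density matrices that belong to $\mathfrak n$, and by $\mathcal S_+$ the set of invertible ones. Let $P$ be the trace-preserving conditional expectation onto $\mathfrak n$, that is, the average of $a\mapsto uau^*$ over the unitaries of $\mathfrak n'$.

For a finite $\Lambda\subset\mathbb Z^d$, let $\mathfrak B_\Lambda$ be the algebra of operators on $(\mathbb C^q)^{\otimes\Lambda}$, and let $\mathfrak B=\bigcup_\Lambda\mathfrak B_\Lambda$. We write $\tau_x$ for translations, $a_x$ for the matrix $a$ acting at site $x$, and $s_i$ for the unitary that swaps the sites $0$ and $e_i$. For $\sigma\in\mathcal S$, $\omega_\sigma$ is the product state with marginal $\sigma$.

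Let $\mathfrak P_\Lambda$ be the algebra generated by the permutations of the sites of $\Lambda$ and by the $a_x$ with $a\in\mathfrak n'$, $x\in\Lambda$. Let $\mathfrak P=\bigcup_\Lambda\mathfrak P_\Lambda$. The commutant of $\mathfrak P_\Lambda$ is the symmetric part of $\mathfrak n^{\otimes\Lambda}$, which is spanned by the $U^{\otimes\Lambda}$ with $U$ unitary in $\mathfrak n$. Thus $\mathfrak P$ consists of all local operators invariant under the unitary group of $\mathfrak n$. Elements of $\mathfrak P_\Lambda$ commute with $\sigma^{\otimes\Lambda}$ and with $\sum_{x\in\Lambda}a_x$, for $\sigma\in\mathcal S$ and $a\in\mathfrak n$.

**Definition 2.1.** *A quantum exchange process is given by finitely many self-adjoint operators $h,v_1,v_2,\dots$ in $\mathfrak P$, such that the translates of the $v_k$ generate $\mathfrak P$ as a unital algebra. Its generator is*
$$\mathcal L=\sum_x\tau_x\,\mathcal L_0\,\tau_{-x},\qquad \mathcal L_0X=\mathrm i[h,X]-\frac12\sum_k[v_k,[v_k,X]].\tag{2.1}$$

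For example, if $\mathfrak n=M_q(\mathbb C)$ one can take $v_i=\sqrt\gamma\,s_i$. The noise then swaps neighbouring sites at rate $\gamma$.

We fix a cube $\Lambda_0$ that supports $h$ and all the $v_k$. For large $N$, formula (2.1) defines a Lindblad generator on the torus $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, which we still call $\mathcal L$. We study the states
$$\rho_t=\exp(tN^2\mathcal L^*)\,\rho_0,$$
whose dependence on $N$ is left implicit.

**Proposition 2.2.** *For large $N$, a state on $\mathbb T_N$ is invariant if and only if it commutes with $\mathfrak P_{\mathbb T_N}$.*

**Proof:** One has $\operatorname{Tr}(\rho\,\mathcal L^*\rho)=-\frac12\sum_{x,k}\operatorname{Tr}|[\tau_xv_k,\rho]|^2$. An invariant state therefore commutes with the $\tau_xv_k$, which generate $\mathfrak P_{\mathbb T_N}$. The converse is clear. $\Box$

*Remark 2.3.* Write $\mathfrak P_{\mathbb T_N}=\bigoplus_\lambda \mathrm{Id}_{E_\lambda}\otimes\mathcal B(F_\lambda)$. The minimal enclosures are the spaces $\mathbb Cx\otimes F_\lambda$ with $0\ne x\in E_\lambda$, and the invariant states are of the form $\bigoplus_\lambda\rho_\lambda\otimes\mathrm{Id}$. If $\mathfrak n$ is not commutative, this is the non-unique decomposition described in [CP, section 7].

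Let $\mathfrak B^0$ be the span of the commutators $[a,W]$ with $a\in\mathfrak P$ and $W\in\mathfrak B$. We will often use the identity
$$[ab,W]=[a,bW]+[b,Wa].\tag{2.2}$$
It shows that $\mathfrak B^0$ is spanned by the $[\tau_xv_k,W]$. It is also spanned by the $W-uWu^*$, where $u$ is a permutation or an on-site unitary from $\mathfrak n'$. In particular, $\mathfrak B^0$ contains $\mathcal L\mathfrak B$ and the differences $a_x-a_y$, and every $\omega_\sigma$ vanishes on it.

For $d$-tuples of matrices we write $p\cdot\theta=\sum_ip_i\theta_i$. For $p\in\mathfrak n^d$ we define a formal sum $\xi_p$ and the associated *current*:
$$\xi_p=\sum_{y\in\mathbb Z^d}\sum_iy_i\,(p_i)_y,\qquad j[p]=\mathcal L_0\,\xi_p\in\mathfrak B^0.\tag{2.3}$$
Only the sites $y\in\Lambda_0$ contribute to $j[p]$.

## 3 Harmonic functionals and the diffusion matrix

Near a macroscopic point, one expects the state to be some $\omega_\sigma$ plus a correction of order $1/N$. On $\mathfrak B^0$ only the correction is visible. In this section we classify the possible corrections, and obtain from them the coefficients of the limiting equation.

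For a matrix $\kappa\ge0$, the Bogoliubov–Kubo–Mori (BKM) product is
$$\langle X,Y\rangle_\kappa=\int_0^1\operatorname{Tr}(\kappa^rX^*\kappa^{1-r}Y)\,dr .$$
Taking $\kappa=\sigma^{\otimes\Lambda}$ with $\Lambda$ large gives a product $\langle X,Y\rangle_\sigma$ on $\mathfrak B$ that does not depend on $\Lambda$. We will also use the GNS product $\omega_\sigma(X^*Y)$. For either product, the associated seminorm $\|X\|_\sigma$ is at most the operator norm $\|X\|$. Moreover, left and right multiplications by $a\in\mathfrak P$ have norm at most $\|a\|$, and their adjoints are the multiplications by $a^*$.

For $\sigma\in\mathcal S_+$, let $K_\sigma$ be the derivative of the logarithm at $\sigma$. Its inverse is $a\mapsto\int_0^1\sigma^ra\,\sigma^{1-r}dr$.

**Definition 3.1.** *Let $\ell$ be a linear functional on $\mathfrak B^0$.*

- *It is harmonic if it is translation invariant and $\ell(\mathcal LF)=0$ for all $F\in\mathfrak B$.*
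- *Its slope is the $d$-tuple $\theta$ of traceless elements of $\mathfrak n$ such that $\operatorname{Tr}(\theta_ia)=\ell(a_{e_i}-a_0)$ for all $a\in\mathfrak n$.*
- *Its energy at $\sigma$ is $\mathcal E_\sigma(\ell)=\frac12\sum_k|v_k|_\ell^2$. Here $|a|_\ell\in[0,\infty]$ is the best constant in the inequality $|\ell([a,W])|\le|a|_\ell\,\|W\|_\sigma$.*

By (2.2), $|ab|_\ell\le|a|_\ell\|b\|+\|a\||b|_\ell$. Hence, if $\ell$ is translation invariant, $a\in\mathfrak P$ and $X\in\mathfrak B^0$,
$$|a|_\ell\le C_a\,\mathcal E_\sigma(\ell)^{1/2},\qquad|\ell(X)|\le C_X\,\mathcal E_\sigma(\ell)^{1/2},\tag{3.1}$$
with constants that do not depend on $\sigma\in\mathcal S$.

We now fix $\sigma\in\mathcal S_+$ and one of the two products. Choose a basis of $M_q(\mathbb C)$, orthonormal for $\operatorname{Tr}(\sigma a^*b)$, that starts with $\mathrm{Id}$ and whose first elements span $\mathfrak n$. We call its elements *letters*. The letters outside $\mathfrak n$ span $\operatorname{Ker}P$, and we call them *outer*. In the BKM case we also choose the letters to be eigenvectors of $a\mapsto\sigma a\sigma^{-1}$. This is possible because that map is self-adjoint and preserves $\mathfrak n$.

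A *word* is a tensor product of letters over $\mathbb Z^d$, all but finitely many of which are $\mathrm{Id}$. Its *type* is the multiset of its other letters, and its *degree* is their number. Words form an orthogonal basis of $\mathfrak B$, and the norm of a word depends only on its type. The space $\mathfrak B^0$ is spanned by the words containing an outer letter and by the differences of two words of the same type.

Any functional on $\mathfrak B^0$ can therefore be written $\ell=\langle\xi,\cdot\,\rangle$, with a formal series $\xi=\sum_wc(w)\,w$. On each type without outer letters, $c$ is defined up to an additive constant. This ambiguity commutes with $\mathfrak P$, and $|a|_\ell=\|[a^*,\xi]\|_\sigma$. Let $\mathcal H$ be the Hilbert space of those $\xi$, modulo the ambiguity, for which $\ell$ is translation invariant and
$$\|\xi\|_{\mathcal H}^2=\frac12\sum_i\|\xi-s_i\xi s_i\|_\sigma^2+\|\xi-P_0\xi\|_\sigma^2<\infty .$$
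Here $P_0$ is $P$ acting at site $0$. The swaps and the on-site copies of $\mathfrak n'$ generate $\mathfrak P$, just as the $\tau_xv_k$ do. So $\|\xi\|^2_{\mathcal H}$ and $\mathcal E_\sigma(\ell)$ are equivalent, uniformly in $\sigma$.

The space $\mathcal H$ is an orthogonal sum over types. Let $\mathcal H_1$ be the part coming from the types made of a single letter of $\mathfrak n$, and let $\mathcal H_2=\mathcal H_1^\perp$. By translation invariance, $\mathcal H_1$ consists of the $\xi_p$ with $\operatorname{Tr}(\sigma p_i)=0$, and $\|\xi_p\|^2_{\mathcal H}=\sum_i\|p_i\|_\sigma^2$.

**Lemma 3.2.** *The series $\Gamma_F=\sum_x\tau_xF$, with $F\in\mathfrak B$, form a dense subspace of $\mathcal H_2$.*

**Proof:** These series lie in $\mathcal H_2$, and it is enough to prove density within one type, of degree $k$ say. A *class* will mean a class modulo translations. We must approximate $c$ by translation-invariant functions supported on finitely many classes.

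If the type has an outer letter, then $c$ is translation invariant. The squared norm is equivalent, with constants depending on the type, to the sum of $|c|^2$ over classes. Truncation gives the result.

Otherwise $k\ge2$. Label the letters, so that $c$ becomes a function of $k$-tuples $\mathbf x$ of distinct sites, with translation-invariant increments. Up to a constant factor, $\|\xi\|_{\mathcal H}^2$ is the sum of $|c(\mathbf x)-c(\mathbf x')|^2$ over the classes of pairs related by a nearest-neighbour transposition of sites.

Two tuples at distance at most $L$ are related by at most $k$ transpositions of nearby sites, and hence by a bounded number of nearest-neighbour transpositions. The Cauchy–Schwarz inequality gives
$$\sum_{\text{classes},\ |\mathbf x-\mathbf x'|\le L}|c(\mathbf x)-c(\mathbf x')|^2\le C_L\|\xi\|_{\mathcal H}^2 .\tag{3.2}$$
If $\mathbf x'$ is the translate of $\mathbf x$ by $e_i$, the increment does not depend on $\mathbf x$. Since $k\ge2$, there are infinitely many classes of such pairs, so this increment is zero. Thus $c$ is translation invariant.

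Extend $c$ to all of $(\mathbb Z^d)^k$ by evaluating it at a tuple of distinct sites within bounded distance, chosen in a translation-covariant way. By (3.2), we obtain a function on $(\mathbb Z^d)^k/\mathbb Z^d\simeq\mathbb Z^{d(k-1)}$ with square-summable gradient.

The Fourier transform of this gradient has the form $\big((e^{\mathrm i\vartheta_n}-1)f(\vartheta)\big)_n$, with $f\in L^2\big(\sum_n|e^{\mathrm i\vartheta_n}-1|^2d\vartheta\big)$. Trigonometric polynomials are dense in that space. So the gradient is an $\ell^2$ limit of gradients of finitely supported functions. Restricting these to tuples of distinct sites, and averaging over the labellings of equal letters, gives the required approximation. $\Box$

**Theorem 3.3.** *Let $\sigma\in\mathcal S_+$. For every slope $\theta$ there is a unique harmonic functional $\ell_\theta$ of finite energy with that slope, and it is the same for the two products. Define a linear map $\mathbf D(\sigma)$ on slopes by*
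$$\ell_\theta(j[p])=-\operatorname{Tr}\big(p\cdot\mathbf D(\sigma)\theta\big),\qquad p\in\mathfrak n^d.$$
*Then:*

1. *$\mathbf D(\sigma)$ preserves self-adjointness and is covariant under the unitaries of $\mathfrak n$;*
2. *there is $c_0>0$, independent of $\sigma$, such that for self-adjoint $\theta$ the BKM energy satisfies*
$$\mathcal E_\sigma(\ell_\theta)=\operatorname{Tr}\big(K_\sigma\theta\cdot\mathbf D(\sigma)\theta\big)\ge c_0\operatorname{Tr}(\theta\cdot K_\sigma\theta);\tag{3.3}$$
3. *$\mathbf D$ is real-analytic on $\mathcal S_+$.*

**Proof:** Let $E$ be the map that applies $P$ at each site of $\Lambda_0$ and then averages over the permutations of $\Lambda_0$. It is the orthogonal projection onto the commutant of $\mathfrak P_{\Lambda_0}$, so $\mathcal L_0E=E\mathcal L_0=0$. Also $\|(1-E)\xi\|_\sigma\le C\|\xi\|_{\mathcal H}$. Therefore
$$\mathfrak a(\xi,\xi')=-\big\langle(1-E)\xi,\ \mathcal L_0(1-E)\xi'\big\rangle$$
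is a bounded form on $\mathcal H$. It is coercive, because $[h,\cdot\,]$ is self-adjoint and so
$$\operatorname{Re}\mathfrak a(\xi,\xi)=\frac12\sum_k\|[v_k,\xi]\|_\sigma^2=\mathcal E_\sigma(\ell).$$
For $\ell=\langle\xi,\cdot\,\rangle$, translation invariance gives
$$\mathfrak a(\xi,\Gamma_F)=-\ell(\mathcal LF),\qquad\mathfrak a(\xi,\xi_p)=-\ell(j[p]).$$
By Lemma 3.2, $\ell$ is harmonic if and only if $\mathfrak a(\xi,\cdot)$ vanishes on $\mathcal H_2$.

If $\xi_p$ is the component of $\xi$ in $\mathcal H_1$, the slope of $\ell$ is $\theta_i=\sigma p_i^*$ in the GNS case, and $\theta_i=K_\sigma^{-1}p_i^*$ in the BKM case. Prescribing $\theta$ thus amounts to prescribing $\xi_p$. The Lax–Milgram lemma on $\mathcal H_2$ gives existence and uniqueness.

The eigenspaces of conjugation by $\sigma^{\otimes\Lambda}$ are preserved by $\mathcal L$, by translations and by commutators with $\mathfrak P$. They are mutually orthogonal for both products, and on each of them the two products are proportional. By linearity we may assume that $a\mapsto\operatorname{Tr}(\theta_ia)$ vanishes outside one eigenspace, the same for all $i$. By uniqueness, so does $\ell_\theta$. Its two energies are then proportional, and the two constructions agree.

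Point 1 follows from uniqueness. For point 2, use the BKM product, so that $p=K_\sigma\theta$. Then
$$\mathfrak a(\xi,\xi)=\mathfrak a(\xi,\xi_p)=\operatorname{Tr}(p\cdot\mathbf D(\sigma)\theta).$$
This number is real by point 1, so it equals $\mathcal E_\sigma(\ell_\theta)$. Coercivity bounds it from below by $c_0\|\xi_p\|_{\mathcal H}^2=c_0\operatorname{Tr}(\theta\cdot K_\sigma\theta)$.

For point 3, use the GNS product. Obtain the letters by the Gram–Schmidt process from a fixed basis adapted to $\mathbb C\,\mathrm{Id}\subset\mathfrak n\subset M_q(\mathbb C)$, so that they are analytic in $\sigma$. Identify the words built for different values of $\sigma$. Permutations and $P_0$ act on words in a way that does not involve $\sigma$, so $\mathcal H_1$, $\mathcal H_2$ and $E$ do not depend on $\sigma$.

The map $\mathcal L_0$ changes only the letters in $\Lambda_0$, and it does so through a finite matrix with analytic entries. Hence $\mathfrak a$ is an analytic family of bounded coercive forms on a fixed Hilbert space. The solution $\xi$, and with it $\mathbf D$, is analytic in $\sigma$. $\Box$

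From now on, $\mathcal E_\sigma$ denotes the BKM energy.

## 4 Entropy production and local limits

We now show that the evolved state is locally described by harmonic functionals, whose total energy is at most the entropy produced. We first recall three known results.

- The function $\kappa\mapsto\langle W,W\rangle_\kappa$ is concave on positive matrices (Lieb [Li]).
- If $\Phi$ is completely positive and trace preserving, then $\langle\Phi^*Y,\Phi^*Y\rangle_\kappa\le\langle Y,Y\rangle_{\Phi(\kappa)}$ (Petz [Pet]).
- A permutation-invariant state on $\mathfrak B$ is a mixture of product states with identical factors (Størmer [St]).

For self-adjoint $W$ and $\kappa>0$, let $O(W,\kappa)$ be the gradient at $\kappa$ of the function $\rho\mapsto\langle W,W\rangle_\rho$. It is continuous in $(W,\kappa)$ and quadratic in $W$. By concavity and homogeneity,
$$\langle W,W\rangle_\rho\le\operatorname{Tr}\rho\,O(W,\kappa)\quad\text{for all }\rho\ge0,\text{ with equality at }\rho=\kappa.\tag{4.1}$$
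In particular $O(W,\kappa)\ge0$.

Let $\rho$ be a faithful state with eigenvalues $\lambda_a$, and let $v$ be self-adjoint. Computing matrix elements in an eigenbasis of $\rho$, set
$$I(\rho,v)=\frac12\sum_{a,b}|v_{ab}|^2(\lambda_a-\lambda_b)(\log\lambda_a-\log\lambda_b).$$
In this section we fix $T>0$ and assume that $\rho_0$ is faithful. Since $\mathcal L^*(\mathrm{Id})=0$, every $\rho_t$ is faithful too. Differentiating the von Neumann entropy $S$ gives
$$\mathcal I_N:=\frac{S(\rho_T)-S(\rho_0)}{N^d}=\int_0^TN^{2-d}\sum_{x,k}I(\rho_t,\tau_xv_k)\,dt\le\log q.\tag{4.2}$$

**Lemma 4.1.** *Let $v\in\mathfrak B_\Lambda$ be self-adjoint, and let $(M_o)$ be a finite family of positive operators acting outside $\Lambda$, with sum $\mathrm{Id}$. For all self-adjoint $W_o\in\mathfrak B_\Lambda$ and positive definite $\kappa_o\in\mathfrak B_\Lambda$,*
$$I(\rho,v)\ge\sum_o\operatorname{Tr}\rho\,\Big(\big(\mathrm i[v,W_o]-\tfrac12O(W_o,\kappa_o)\big)\otimes M_o\Big).$$
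*Moreover, $|\operatorname{Tr}\rho\,[v,W]|\le3\|W\|\,I(\rho,v)^{1/2}$ for every operator $W$ on the torus.*

**Proof:** In an eigenbasis of $\rho$ one has $\langle W,W\rangle_\rho=\sum|W_{ab}|^2\frac{\lambda_a-\lambda_b}{\log\lambda_a-\log\lambda_b}$. Completing the square gives, for self-adjoint $W$,
$$I(\rho,v)\ge\operatorname{Tr}\rho\,\mathrm i[v,W]-\tfrac12\langle W,W\rangle_\rho .$$
The second claim follows from $\langle W,W\rangle_\rho\le\|W\|^2$, by rescaling $W$ and treating real and imaginary parts separately.

For the first, take $W=\sum_oW_o\otimes M_o$. Petz's inequality, for the map $\rho\mapsto\bigoplus_o\rho_o$ with $\rho_o=\operatorname{Tr}_{\Lambda^c}(\rho M_o)$, gives $\langle W,W\rangle_\rho\le\sum_o\langle W_o,W_o\rangle_{\rho_o}$. We conclude by (4.1). $\Box$

Combine the second claim with (2.2), (4.2) and the Cauchy–Schwarz inequality. For $a\in\mathfrak P$ and any measurable family of operators $W_{t,x}$ on the torus, we obtain
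$$\int_0^TN^{1-d}\sum_x\big|\operatorname{Tr}\rho_t\,[\tau_xa,W_{t,x}]\big|\,dt\le C_{a,T}\,\sup_{t,x}\|W_{t,x}\|.\tag{4.3}$$

The local state cannot be read off from commuting observables, so we estimate it by a generalized measurement. Choose finitely many positive $M_o\in\mathfrak n$ that span $\mathfrak n$ and sum to $\mathrm{Id}$. There are then self-adjoint $y_o\in\mathfrak n$ such that $\sum_o\operatorname{Tr}(\sigma M_o)\,y_o=\sigma$ for all $\sigma\in\mathcal S$. Let $\mathcal C\supset\mathcal S$ be the convex hull of the $y_o$.

We perform this measurement at each site of the box $B_R=\{R+1,\dots,2R\}^d$. For an outcome $\mathbf o=(o_x)_{x\in B_R}$, let $M_{\mathbf o}=\bigotimes_xM_{o_x}$ and $\hat\sigma(\mathbf o)=R^{-d}\sum_xy_{o_x}$.

Let $\mathbb T^d$ be the unit torus, and let $Z=[0,T]\times\mathbb T^d\times\mathcal C$, with points $z=(t,u,\sigma)$. For a continuous $X:Z\to\mathfrak B_\Lambda$, for $R$ so large that $B_R$ is far from $\Lambda$, and for $N$ much larger than $R$, define
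$$\langle\!\langle X\rangle\!\rangle=\int_0^TN^{-d}\sum_{x\in\mathbb T_N}\operatorname{Tr}\rho_t\,\tau_x\Big(\sum_{\mathbf o}X\big(t,\tfrac xN,\hat\sigma(\mathbf o)\big)\otimes M_{\mathbf o}\Big)\,dt .$$
Below, $\operatorname{Lim}$ means that $N\to\infty$ first and $R\to\infty$ afterwards, along subsequences.

**Proposition 4.2.** *Given any subsequence of values of $N$, one can extract subsequences in $N$ and $R$ with the following property. There are a measure $\pi$ on $[0,T]\times\mathbb T^d\times\mathcal S$ with marginal $dt\,du$, and a measurable family of functionals $\ell_z$ on $\mathfrak B^0$, real on self-adjoint elements, such that:*

1. *$\operatorname{Lim}\langle\!\langle X\rangle\!\rangle=\int\omega_\sigma(X(z))\,d\pi(z)$;*
2. *$\operatorname{Lim}N\langle\!\langle X\rangle\!\rangle=\int\ell_z(X(z))\,d\pi(z)$ if $X$ takes values in $\mathfrak B^0$;*
3. *$\int\mathcal E_\sigma(\ell_z)\,d\pi(z)\le\lim\mathcal I_N$;*
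4. *$\ell_z$ is harmonic for $\pi$-almost every $z$.*

**Proof:** The functionals $f\mapsto\langle\!\langle f\,\mathrm{Id}\rangle\!\rangle$ are positive measures of mass $T$ on $Z$. For $Y\in\mathfrak B^0$, (4.3) gives $N|\langle\!\langle fY\rangle\!\rangle|\le C_Y\sup|f|$, uniformly in $N$ and $R$. Since $\mathfrak B^0$ has countable dimension, a diagonal extraction makes all these measures converge weakly. We may also assume that $\mathcal I_N$ converges. Let $\pi$ be the limit of the first family.

*Point 1.* It is enough to take $X=g(t,u)f(\sigma)Y$ with $g\ge0$. Consider the positive functionals
$$Y'\mapsto\int_0^TN^{-d}\sum_xg(t,\tfrac xN)\operatorname{Tr}\rho_t\,\tau_xY'\,dt .$$
By (4.3), any of their limit points as $N\to\infty$ vanishes on $\mathfrak B^0$. It is therefore invariant under permutations and under $P$ at each site. By Størmer's theorem it is, up to normalization, a mixture of the $\omega_\sigma$ with $\sigma\in\mathcal S$.

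Under $\omega_\sigma$, the outcomes are independent of each other and of $Y$. Moreover $\hat\sigma\to\sigma$ in probability as $R\to\infty$, uniformly in $\sigma$. So in the limit we may replace $Y$ by any continuous extension to $\mathcal C$ of the scalar function $\sigma\mapsto\omega_\sigma(Y)$. The choice $f=\operatorname{dist}(\cdot,\mathcal S)$ shows in the same way that $\pi$ is carried by $\sigma\in\mathcal S$.

*Points 2 and 3.* Fix $y\in\mathbb Z^d$ and a large $\Lambda$. Let $W_k:Z\to\mathfrak B_\Lambda$ be continuous and self-adjoint. Let $\kappa:Z\to\mathfrak B_\Lambda$ be continuous, positive definite, and equal to $\sigma^{\otimes\Lambda}+\varepsilon$ when $\sigma\in\mathcal S$. Apply Lemma 4.1 to $\tau_{x+y}v_k$ and the translates of $W_k/N$, and insert the result in (4.2):
$$\sum_k\Big(N\langle\!\langle\mathrm i[\tau_yv_k,W_k]\rangle\!\rangle-\tfrac12\langle\!\langle O(W_k,\kappa)\rangle\!\rangle\Big)\le\mathcal I_N .$$
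Since $O\ge0$, (4.1) gives $\omega_\sigma(O(W_k,\kappa))\le\langle W_k,W_k\rangle_{\sigma^{\otimes\Lambda}+\varepsilon}$. Using point 1 and letting $\varepsilon\to0$, we get
$$\sum_k\Big(\operatorname{Lim}N\langle\!\langle\mathrm i[\tau_yv_k,W_k]\rangle\!\rangle-\frac12\int\|W_k(z)\|_\sigma^2\,d\pi\Big)\le\lim\mathcal I_N.\tag{4.4}$$
Take one $W_k$ equal to $fW$, with $f$ scalar, and the others zero. Then (4.4) shows that the measure $f\mapsto\operatorname{Lim}N\langle\!\langle f\,[\tau_yv_k,W]\rangle\!\rangle$ has a density in $L^2(\pi)$. Such commutators span $\mathfrak B^0$, and choosing densities on a countable basis defines $\ell_z$. This proves point 2.

By approximation in $L^2(\pi)$, (4.4) with $y=0$ extends to measurable $W_k$ taking finitely many values. Point 3 follows, because
$$\mathcal E_\sigma(\ell_z)=\sum_k\,\sup_{W=W^*}\big(\ell_z(\mathrm i[v_k,W])-\tfrac12\|W\|_\sigma^2\big)$$
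and the supremum can be taken over a fixed countable set.

*Point 4.* Let $f$ be a smooth function on $Z$, and let $\Theta_{t,x}=\tau_x\sum_{\mathbf o}f(t,x/N,\hat\sigma(\mathbf o))M_{\mathbf o}$. For $Y\in\mathfrak B^0$, summation by parts gives
$$N\langle\!\langle f\,(\tau_{e_i}Y-Y)\rangle\!\rangle=\int_0^TN^{1-d}\sum_x\operatorname{Tr}\rho_t\,(\Theta_{t,x-e_i}-\Theta_{t,x})\,\tau_xY\,dt .$$
The difference of the two $\Theta$'s has norm $O(1/N+1/R)$ and is supported far from $\tau_xY$. By (4.3) the limit is zero. So $\ell_z$ is translation invariant for almost every $z$.

Next, let $F\in\mathfrak B$ and $G_t=N^{-d}\sum_x\Theta_{t,x}\,\tau_xF$. Both $G_t$ and $\partial_tG_t$ are bounded, so the evolution equation gives
$$N\int_0^T\operatorname{Tr}\rho_t\,\mathcal LG_t\,dt=O(1/N).$$
For large $R$,
$$\mathcal L(\Theta_{t,x}\,\tau_xF)=\Theta_{t,x}\,\tau_x\mathcal LF+(\mathcal L\Theta_{t,x})\,\tau_xF .$$
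The operator $\Theta_{t,x}$ is a symmetric element of $\mathfrak n^{\otimes(x+B_R)}$. It is therefore annihilated by all terms of $\mathcal L$, except for the $O(R^{d-1})$ terms that cross the boundary of $x+B_R$.

For such a term, supported in $y+\Lambda_0$, freeze the outcomes at the sites of $y+\Lambda_0$. This changes $\Theta_{t,x}$ by $O(R^{-d})$ and produces an operator that the term annihilates. The contribution of that term is thus a sum of commutators $[\tau_ya,W]$, with $a\in\{h,v_k\}$ and $\|W\|=O(R^{-d})$.

By (4.3), $N\langle\!\langle f\,\mathcal LF\rangle\!\rangle=O(1/R+1/N)$. Since $f$ is arbitrary, $\ell_z(\mathcal LF)=0$ almost everywhere. $\Box$

## 5 The hydrodynamic limit

We can now state our main result. The limiting equation, for a profile $\varphi(t,u)\in\mathcal S_+$, is
$$\partial_t\varphi=\operatorname{div}\big(\mathbf D(\varphi)\nabla\varphi\big),\qquad u\in\mathbb T^d.\tag{5.1}$$
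By (3.3), the principal symbol of the operator $-\operatorname{div}\mathbf D\nabla$ has its spectrum in the open right half-plane at non-zero frequencies. The system is therefore parabolic, and every smooth profile with values in $\mathcal S_+$ gives rise to a unique maximal smooth solution ([Am], [Ta, chapter 15]). We write $H(\rho|\nu)=\operatorname{Tr}\rho(\log\rho-\log\nu)$ for the relative entropy.

**Theorem 5.1.** *Consider a quantum exchange process. Let $\varphi$ be a smooth solution of (5.1) on $[0,T_0]\times\mathbb T^d$ with values in $\mathcal S_+$, and let $\nu_t=\bigotimes_{x\in\mathbb T_N}\varphi(t,x/N)$. If $N^{-d}H(\rho_0|\nu_0)\to0$, then*
$$N^{-d}H(\rho_t|\nu_t)\underset{N\to\infty}{\longrightarrow}0\qquad\text{for every }t\in[0,T_0].$$

**Proof:** Let $\mathsf H_N(t)=N^{-d}H(\rho_t|\nu_t)$, which is uniformly bounded, and let $\mathsf H=\limsup_N\mathsf H_N$. Mixing $\rho_0$ with the maximally mixed state, with weight $1/N$, changes $\mathsf H_N$ by $O(1/N)$. So we may assume that $\rho_0$ is faithful. Fix $T\le T_0$ and apply Proposition 4.2 to a subsequence along which $\mathsf H_N(T)\to\mathsf H(T)$.

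*Step 1: the entropy balance.* Let $\mu=\log\varphi$, so that $\log\nu_t=\sum_x\mu(t,x/N)_x$. By Taylor's formula and (2.3),
$$\mathcal L\log\nu_t=\frac1N\sum_x\tau_x\,j\big[\nabla\mu(t,\tfrac xN)\big]+\frac1{N^2}\sum_x\tau_xY_{t,x},$$
where the $Y_{t,x}$ are bounded elements of the finite-dimensional space $\mathcal L_0\mathfrak B_{\Lambda_0}\subset\mathfrak B^0$. Using (4.3) for the remainder, we obtain
$$\mathsf H_N(T)-\mathsf H_N(0)=-\mathcal I_N-N\langle\!\langle j[\nabla\mu]\rangle\!\rangle-\langle\!\langle(\partial_t\mu)_0\rangle\!\rangle+O(1/N).$$
Since $\operatorname{Tr}(\varphi\,\partial_t\mu)=0$, Proposition 4.2 gives, with $\delta=\sigma-\varphi(t,u)$,
$$\mathsf H(T)\le\int\Big(-\mathcal E_\sigma(\ell_z)-\ell_z(j[\nabla\mu])-\operatorname{Tr}(\delta\,\partial_t\mu)\Big)\,d\pi.\tag{5.2}$$

Let $\theta(z)$ be the slope of $\ell_z$, and let $\beta=\theta-\nabla\varphi$. For smooth $b(t,u)\in\mathfrak n$, summation by parts gives $N\langle\!\langle b_{e_i}-b_0\rangle\!\rangle=-\langle\!\langle(\partial_ib)_0\rangle\!\rangle+O(1/N)$. The marginal of $\pi$ is $dt\,du$, so for every smooth $A(t,u)\in\mathfrak n^d$,
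$$\int\Big(\operatorname{Tr}(\beta\cdot A)+\operatorname{Tr}(\delta\operatorname{div}A)\Big)\,d\pi=0.\tag{5.3}$$
We choose $A=K_\varphi Q$, where $Q=\mathbf D(\varphi)\nabla\varphi$. Let $\Psi(z)$ be the sum of the integrands in (5.2) and (5.3).

*Step 2: $\Psi\le C|\delta|^2$ almost everywhere.* Fix $r_0>0$ so small that the states within distance $r_0$ of the range of $\varphi$ form a compact subset of $\mathcal S_+$. If $|\delta|>r_0$, then (3.1) gives
$$\Psi\le-\mathcal E_\sigma(\ell_z)+C\,\mathcal E_\sigma(\ell_z)^{1/2}+C\le C',$$
which is enough.

Suppose now that $|\delta|\le r_0$. The functional $\ell_z$ is harmonic and has finite energy, so $\ell_z=\ell_\theta$ by Theorem 3.3. As $\nabla\mu=K_\varphi\nabla\varphi$, we get
$$\mathcal E_\sigma(\ell_z)+\ell_z(j[\nabla\mu])=\operatorname{Tr}\big((K_\sigma\theta-K_\varphi\nabla\varphi)\cdot\mathbf D(\sigma)\theta\big).$$
Write $K'[\delta]$ for the derivative of $K$ at $\varphi$ in the direction $\delta$. We have
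$$K_\sigma\theta-K_\varphi\nabla\varphi=K_\sigma\beta+K'[\delta]\nabla\varphi+O(|\delta|^2),\qquad\mathbf D(\sigma)\theta=Q+\mathbf D(\sigma)\beta+O(|\delta|).$$
The last trace is therefore
$$\operatorname{Tr}\big(K_\sigma\beta\cdot\mathbf D(\sigma)\beta\big)+\operatorname{Tr}(\beta\cdot A)+\operatorname{Tr}\big(Q\cdot K'[\delta]\nabla\varphi\big)+O\big(|\delta|^2+|\delta||\beta|\big).$$

On the other hand, (5.1) gives $\operatorname{div}A=\partial_t\mu+\sum_iK'[\partial_i\varphi]Q_i$. The trilinear form $\operatorname{Tr}(a\,K'[b]\,c)$ is the third derivative of $\operatorname{Tr}\sigma\log\sigma$, so it is symmetric. All terms of first order in $\Psi$ therefore cancel, and
$$\Psi=-\operatorname{Tr}\big(K_\sigma\beta\cdot\mathbf D(\sigma)\beta\big)+O\big(|\delta|^2+|\delta||\beta|\big).$$
By (3.3) and $K_\sigma\ge1$, the first term is at most $-c_0|\beta|^2$. This proves the claim, and hence $\mathsf H(T)\le C\int|\delta|^2d\pi$.

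*Step 3: conclusion.* Let $\mathbb P$ and $\mathbb Q$ be classical laws, and suppose that under $\mathbb Q$ the variable $V$ is an average of $n$ independent, uniformly bounded variables. Hoeffding's inequality and the entropy inequality give
$$\mathbb E_{\mathbb P}|V-\mathbb E_{\mathbb Q}V|^2\le\frac Cn\big(H(\mathbb P|\mathbb Q)+1\big).\tag{5.4}$$
Measure $(M_o)$ at every site, and let $\mathbb P$ and $\mathbb Q$ be the laws of the outcomes in the states $\rho_t$ and $\nu_t$. Then $\mathbb Q$ is a product measure. Shearer's inequality and the monotonicity of relative entropy give
$$\sum_xH(\mathbb P_{x+B_R}|\mathbb Q_{x+B_R})\le R^dH(\mathbb P|\mathbb Q)\le R^dH(\rho_t|\nu_t).$$
Under $\mathbb Q$, the estimator on $x+B_R$ has mean $\varphi(t,x/N)+O(R/N)$. Applying (5.4) to each box and passing to the limit, we find $\int|\delta|^2d\pi\le C\int_0^T\mathsf H(t)\,dt$.

Thus $\mathsf H(T)\le C\int_0^T\mathsf H(t)\,dt$ for all $T\le T_0$, with $C$ independent of $T$. By Gronwall's lemma, $\mathsf H=0$. $\Box$

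The theorem implies a law of large numbers for every local observable, conserved or not.

**Corollary 5.2.** *Under the assumptions of Theorem 5.1, for every self-adjoint $X\in\mathfrak B$, every real continuous $g$ and every $t\le T_0$,*
$$\operatorname{Tr}\rho_t\Big(N^{-d}\sum_xg(\tfrac xN)\,\tau_xX-\int_{\mathbb T^d}g(u)\,\omega_{\varphi(t,u)}(X)\,du\Big)^2\underset{N\to\infty}{\longrightarrow}0 .$$

**Proof:** Split the sum into a bounded number of sums, each made of terms with disjoint supports. The terms of one such sum commute, and they are independent in the state $\nu_t$. Apply (5.4) to their joint laws in $\rho_t$ and $\nu_t$, whose relative entropy is $o(N^d)$. The triangle inequality for the norm $(\operatorname{Tr}\rho_tY^*Y)^{1/2}$ concludes the proof. $\Box$

## 6 Spin one-half: validity for all times

Solutions of parabolic systems can lose regularity in finite time. In this section we show that the symmetry prevents this when $q=2$ and $\mathfrak n=M_2(\mathbb C)$. Write $\sigma=\frac12(\mathrm{Id}+m\cdot\Sigma)$, where $\Sigma$ is the vector of Pauli matrices and $|m|<1$. Equation (5.1) becomes
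$$\partial_tm=\sum_{i,j}\partial_i\big(\mathbf D^{ij}(m)\,\partial_jm\big),\tag{6.1}$$
with real $3\times3$ matrices $\mathbf D^{ij}(m)$.

For $m\ne0$, these matrices commute with the rotations about $m$. They therefore preserve $\mathbb Rm$ and $m^\perp$, and the quadratic form of $K_\sigma$ is scalar on each of these two spaces. Applying (3.3) to each space separately, and using continuity at $m=0$, we get
$$\sum_{i,j}\zeta_i\cdot\mathbf D^{ij}(m)\zeta_j\ge c_0\sum_i|\zeta_i|^2,\qquad m\cdot\mathbf D^{ij}(m)\zeta=a^{ij}\,m\cdot\zeta.\tag{6.2}$$
Here $(a^{ij})$ is an elliptic scalar matrix. By covariance and analyticity, it is a smooth function of $|m|^2$.

We use three standard facts. In the first and the last, the solution takes values in a fixed closed ball $\{|m|\le m_*\}$ with $m_*<1$.

- **Continuation** ([Am], [Ta, chapter 15]). A smooth solution of (6.1) on $[0,T_*)$, with $T_*<\infty$, that is uniformly Hölder continuous extends beyond $T_*$.
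- **Gaussian lower bound** ([Ar]). If $a$ is symmetric, bounded and uniformly elliptic, the fundamental solution of $\partial_t-\operatorname{div}(a\nabla)$ is at least $C^{-1}s^{-d/2}e^{-C|u-u'|^2/s}$ at time separation $s$.
- **Regularity from small oscillation** ([GS]). There are $\varepsilon_0,\alpha,C>0$ with the following property. Suppose that $m$ solves (6.1) on the cylinder $\mathcal Q_r=(t_0-r^2,t_0]\times B(u_0,r)$, and that the mean of $|m-e|^2$ over $\mathcal Q_r$ is at most $\varepsilon_0$ for some constant vector $e$. Then, for all $r'\le r$, the mean square oscillation of $m$ on $\mathcal Q_{r'}$ is at most $C(r'/r)^{2\alpha}$.

**Theorem 6.1.** *Consider a quantum exchange process with $\mathfrak n=M_2(\mathbb C)$, in any dimension. For every smooth initial profile with $|m|<1$, equation (6.1) has a smooth solution on $[0,\infty)\times\mathbb T^d$, and $|m|\le\max|m(0,\cdot)|$. Theorem 5.1 and Corollary 5.2 therefore hold at all times.*

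**Proof:** Let $m$ be the maximal solution, defined on $[0,T_*)$ and viewed as a periodic function on $\mathbb R^d$. By (6.2), the function $w=\frac12|m|^2$ satisfies
$$\partial_tw-\operatorname{div}(a\nabla w)\le-c_0|\nabla m|^2.\tag{6.3}$$
Since $a$ is a function of $w$, its antisymmetric part does not contribute, and we may take $a$ symmetric. The maximum principle gives the bound on $|m|$.

Suppose that $T_*<\infty$. Let $t_0\in[T_*/2,T_*)$, $u_0\in\mathbb R^d$ and $L\ge1$. Apply Duhamel's formula to (6.3) at the point $(t_0,u_0)$, and use $0\le w\le\frac12$ and the Gaussian lower bound. With the change of variable $t=t_0-r^2$, this gives
$$\int_0^{\sqrt{T_*/2}}\Big(r^{2-d}\int_{B(u_0,Lr)}|\nabla m(t_0-r^2,u)|^2\,du\Big)\frac{dr}r\le C_L .$$
The integral of $dr/r$ diverges at zero. So for each $\eta>0$ there is $r\ge r(L,\eta)>0$ at which the bracket is at most $\eta$, where $r(L,\eta)$ does not depend on $(t_0,u_0)$.

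Let $e$ be the mean of $m(t_0-r^2,\cdot)$ over $B(u_0,Lr)$, and let
$$V(t)=r^{-d}\int_{\mathbb R^d}e^{-|u-u_0|/r}\,|m(t,u)-e|^2\,du .$$
We use Poincaré's inequality inside the ball and $|m-e|\le2$ outside it, and obtain
$$V(t_0-r^2)\le CL^2\eta+CL^de^{-L}.$$
Multiplying (6.1) by $e^{-|u-u_0|/r}(m-e)$, integrating by parts and using (6.2) gives $V'\le Cr^{-2}V$. So the same bound, with a larger constant, holds on all of $[t_0-r^2,t_0]$.

Choose $L$ large and then $\eta$ small, so that the mean of $|m-e|^2$ over $\mathcal Q_r$ is at most $\varepsilon_0$. The third fact then gives a power decay of the oscillation, uniformly in $(t_0,u_0)$. By Campanato's criterion, $m$ is uniformly Hölder continuous up to time $T_*$. It therefore extends beyond $T_*$, which is a contradiction. $\Box$

## 7 Examples and applications

**Example 7.1.** The noisy Heisenberg model is given by $\mathfrak n=M_2(\mathbb C)$, $h=J\sum_is_i$ and $v_i=\sqrt\gamma\,s_i$, with $J\in\mathbb R$ and $\gamma>0$.

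**Proposition 7.2.** *For this model, equation (6.1) is (1.1). The coefficients are analytic functions of $|m|\in[0,1)$, and*
$$\gamma\le D_\parallel\le\gamma+\frac{J^2}\gamma,\qquad D_\perp\ge\gamma,\qquad\big|D_\perp+\mathrm i\Omega-(\gamma+\mathrm iJ|m|)\big|\le(1-|m|^2)\,\frac{J^2}\gamma .$$
*If $J\ne0$, the precession coefficient $\Omega$ vanishes for only finitely many values of $|m|$.*

**Proof:** The lattice symmetries force $\mathbf D^{ij}$ to be diagonal in $(i,j)$, with equal diagonal entries. Covariance under rotations then gives the form (1.1), and analyticity comes from Theorem 3.3.

We use the GNS product, and write $\nabla_i\xi=\xi-s_i\xi s_i$. Since $[s_i,\xi]=-(\nabla_i\xi)s_i$,
$$\mathfrak a(\xi,\xi')=\gamma\,(\xi,\xi')_{\mathcal H}+\mathrm iJ\,(\xi,U\xi')_{\mathcal H},\qquad(\xi,U\xi')_{\mathcal H}=\frac12\sum_i\langle\nabla_i\xi,(\nabla_i\xi')s_i\rangle .$$
The operator $U$ is a self-adjoint contraction. Let $\theta_i=\sigma p_i^*$. From $\operatorname{Tr}((a\otimes b)s_i)=\operatorname{Tr}(ab)$ one finds
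$$\mathfrak a(\xi_p,\xi_p)=\operatorname{Tr}\big(p\cdot(\gamma\theta+\mathrm iJ[\sigma,\theta])\big),\qquad\|\xi_p\|_{\mathcal H}^2=\operatorname{Tr}(p\cdot\theta).$$

Take $m$ along the third axis. Let $\theta$ have a single non-zero component, proportional to $\Sigma^3$ or to $\Sigma^1+\mathrm i\Sigma^2$, and normalize it so that $\|\xi_p\|_{\mathcal H}=1$. Then $\mathbf D\theta=\lambda\theta$ and $[\sigma,\theta]=b\,\theta$, where $(\lambda,b)$ is $(D_\parallel,0)$ in the first case and $(D_\perp+\mathrm i\Omega,|m|)$ in the second. Hence $(\xi_p,U\xi_p)_{\mathcal H}=b$, and the component of $U\xi_p$ in $\mathcal H_2$ has norm at most $\sqrt{1-b^2}$.

Let $\xi=\xi_p+\xi_2$ represent $\ell_\theta$. The real part of the relation $\mathfrak a(\xi,\xi_2)=0$ gives $\gamma\|\xi_2\|_{\mathcal H}\le|J|\sqrt{1-b^2}$. Therefore
$$\lambda=\mathfrak a(\xi,\xi_p)=\gamma+\mathrm iJb+\mathrm iJ\,(\xi_2,U\xi_p)_{\mathcal H},$$
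and the last term has modulus at most $(1-b^2)J^2/\gamma$. Also $\operatorname{Re}\lambda=\operatorname{Re}\mathfrak a(\xi,\xi)=\gamma\|\xi\|_{\mathcal H}^2\ge\gamma$.

Finally, $\Omega$ extends to an odd analytic function on $(-1,1)$, and $\Omega\to J$ as $|m|\to1$. If $J\neq0$, it therefore has finitely many zeros. $\Box$

*Remark 7.3.* The coefficients are finite for every $\gamma>0$, including at $m=0$ in dimension one. This agrees with the prediction of [CLH]. For $|J|\ll\gamma$, equation (1.1) is $\partial_tm=\gamma\Delta m-J\,m\times\Delta m$, up to corrections of order $J^2/\gamma$ in the coefficients.

**Example 7.4.** In the same model, start from a spin helix: $m_3$ is constant and $m_1+\mathrm im_2=\psi\,e^{\mathrm ik\cdot u}$, with $k\in2\pi\mathbb Z^d$. Then $|m|$ is constant in space, the helical form is preserved, and (1.1) reduces to
$$\frac{d\psi}{dt}=-|k|^2\Big(D_\perp-\mathrm i\,\Omega\,\frac{m_3}{|m|}\Big)\psi .$$
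The helix rotates as it decays, at a speed that depends on the polarization. This is the Leggett–Rice effect (see [Le]), and Corollary 5.2 derives it from the microscopic dynamics.

**Example 7.5.** We return to open quantum random walks. Let the one-site space be $\mathbb C\oplus\mathfrak h$, where the first summand stands for an empty site and $\mathfrak h$ is finite-dimensional. Given operators $L_1,\dots,L_d$ on $\mathfrak h$, let $c_i$ move a walker from $0$ to an empty site $e_i$ while applying $L_i$ to its internal state.

The noise operators $(c_i+c_i^*)/\sqrt2$ and $\mathrm i(c_i-c_i^*)/\sqrt2$ generate the jumps $c_i$ and $c_i^*$. For a single walker, this is a continuous-time open quantum random walk in the sense of [Pel], with transitions $L_i$ and $L_i^*$. For many walkers, it is the corresponding exclusion process.

Let $\mathfrak n=\mathbb C\oplus\{L_i,L_i^*\}'$, so that $c_i\in\mathfrak P$. Add swaps and an on-site noise generating $\mathfrak n'$, at any positive rates, together with any invariant finite-range interaction. The result is a quantum exchange process, to which Theorem 5.1 applies.

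If the $L_i$ and $L_i^*$ act irreducibly on $\mathfrak h$, then (5.1) is a scalar equation for the density of walkers. If $\mathfrak h$ has a unique decomposition into irreducible subspaces, it is a system for their populations. If that decomposition is not unique, then $\mathfrak n$ is not commutative, and the coherences described in [CP] become hydrodynamic fields.
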